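# Existence and uniqueness of the bivariant Chern class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fulton and MacPherson asked whether MacPherson's Chern class extends to a Grothendieck transformation from bivariant constructible functions to bivariant homology, and whether the extension is unique. We answer both questions affirmatively, with integer coefficients, for all morphisms of complex algebraic varieties. We also prove that their bivariant Riemann–Roch transformation is unique.

## 1. Introduction

A *variety* is a reduced separated scheme of finite type over $\mathbb C$. Fibre products carry the reduced structure. Open and closed subsets are Zariski open and closed unless stated otherwise. Sheaves and cohomology refer to the classical topology.

For $f:X\to Y$, let $\mathbb H^i(X\to Y)=H^i(X,f^!\mathbb Z)$ be bivariant homology [FM, §§3.1, 7.3]. Let $\mathbb F(X\to Y)$ be the group of constructible functions satisfying the local Euler condition, made precise in §2. A smooth morphism $h$ has an orientation $[h]\in\mathbb H$, and the constant function $1$ gives an element $1_h\in\mathbb F$.

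A *bivariant Chern class* is a family of homomorphisms $\gamma:\mathbb F(X\to Y)\to\mathbb H^*(X\to Y)$ that commutes with products, proper pushforwards and all base changes, and satisfies
$$\gamma(1_{M\to pt})=c(TM)\cap[M]\qquad\text{for smooth }M.$$
Its existence and uniqueness were posed as problems in [FM].

**Previous results.**

- Brasselet [B] proved existence for cellular morphisms of analytic varieties embeddable in manifolds. Sabbah [Sa] gave another construction, using bivariant cycles. Zhou [Z] showed that the two agree when the target is a smooth curve.
- Yokura [Y] proved uniqueness for smooth targets. Schürmann [Sch] and Brasselet–Schürmann–Yokura [BSY] extended this to targets that are homology manifolds. The uniqueness results for Riemann–Roch in [Y, BSY] have the same restrictions.
- For arbitrary targets, uniqueness was known after replacing $\mathbb H$ by an operational Chow theory [EY] or by a subquotient of $\mathbb H$ [BSY].

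These uniqueness arguments test a bivariant class against algebraic homology classes. Such tests cannot settle the general case. For example, the generator of $H^1$ of a nodal cubic vanishes on every smooth variety mapping to the cubic.

**Theorem A.** *On the category of complex varieties there is exactly one bivariant Chern class $\gamma:\mathbb F\to\mathbb H$. It satisfies $\gamma(1_h)=c(T_h)\bullet[h]$ for every smooth morphism $h$. Uniqueness also holds with rational coefficients, and on the subcategory of quasi-projective varieties.*

The formula for $\gamma(1_h)$ is the "strong normalization" that was left open for Brasselet's class in [SY, §1]. Theorem A also gives the Verdier–Riemann–Roch formula $c_*(\alpha\cdot f^*\beta)=\gamma(\alpha)\bullet c_*(\beta)$ for all $f$, all $\alpha\in\mathbb F(X\to Y)$ and all constructible $\beta$ on $Y$.

**Theorem B.** *On complex quasi-projective schemes, the Riemann–Roch transformation $\tau:\mathbb K_{\rm alg}\to\mathbb H_{\mathbb Q}$ of [FM, Part II] is the only Grothendieck transformation with $\tau(\mathcal O_M)=\operatorname{td}(TM)\cap[M]$ for smooth $M$.*

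Both halves of Theorem A follow from one structure theorem (Theorem 4.3). After stabilization, the chain complex of families of constructible functions on $X$ is locally the singular chain complex of $X$ with one polynomial variable adjoined. The Chern class is the inverse of this equivalence, so we also obtain a new proof of MacPherson's theorem [Mac]. Uniqueness reduces to a statement about the Steenrod algebra.

We use resolution of singularities, flattening, Chow's lemma and Nagata compactification freely. Non-algebraic analytic spaces are not treated.

## 2. The local Euler condition

For a holomorphic function $h$ on a complex space and a constructible function $\varphi$, the nearby function on $h^{-1}(0)$ is
$$\psi_h\varphi(x)=\chi\big(B_\epsilon(x)\cap h^{-1}(s);\varphi\big),\qquad 0<|s|\ll\epsilon\ll1.$$
The operator $\psi$ commutes with proper pushforward and smooth pullback; see [V]. Primes will denote base change. We write $\operatorname{supp}\varphi$ for the closure of $\{\varphi\ne0\}$.

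**Definition.** An algebraically constructible function $\alpha$ on $X$ lies in $\mathbb F(X\xrightarrow{f}Y)$ if, for every holomorphic map $D\to Y$ from a disc,
$$\psi_{f'}\alpha'=\alpha'|_{f'^{-1}(0)}.\tag{1}$$
The operations are pullback of functions, Euler integration along proper maps, and the product $\alpha\bullet\beta=\alpha\cdot f^*\beta$.

**Remark 2.1.** Condition (1) is the local Euler condition $\alpha(x)=\chi(B_\epsilon(x)\cap f^{-1}(y);\alpha)$, with $y$ approaching $f(x)$ along arcs. One sometimes requires this equality for all $y$ in a neighbourhood of $f(x)$ depending on $\epsilon$. That uniform condition implies (1), so our class is defined on all such functions. For general morphisms, however, the uniform condition is not preserved by products.

To see this, take coordinates $(w,x,b)$ on $\mathbb C^3$ and put $a=w^2-bx$. The local degree of the double cover $(x-2w,a,b):\mathbb C^3\to\mathbb C^3$ is $\mu=1+1_{\{w=b\}}$. Compose this cover with the projection to $(a,b)$. Take $0<b\ll\epsilon$, $x_0=\epsilon-b/2$ and $a=-bx_0$. The part of the fibre inside $B_\epsilon(0)$ is a double cover of the convex set $b|x-x_0|+|x|^2<\epsilon^2-b^2$, branched at $x_0$. It is a disc missing $\{w=b\}$, so its weighted Euler characteristic is $1\ne\mu(0)$.

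Remark 6.2 shows that uniqueness also holds for smaller versions of $\mathbb F$.

Condition (1) is stable under base change, proper pushforward and restriction to open subsets. To handle products, consider a stronger condition: for every holomorphic $Y'\to Y$, every holomorphic function $h$ on $Y'$, and every constructible $\beta$ on $Y'$,
$$\psi_{hf'}(\alpha'\cdot f'^*\beta)=\alpha'\cdot f'^*\psi_h\beta.\tag{2}$$
Condition (2) is local on $X$. It is stable under base change, products and proper pushforward, and it holds for the function $1$ when $f$ is smooth.

**Degree functions.** Let $\pi:Z\to B$ be finite and surjective of degree $d$, with $Z$ irreducible and $B$ smooth and connected. Let $\mu(z)$ be the local degree of $\pi$ at $z$. If $B'$ is the normalization of $B$ in a Galois closure of $\mathbb C(Z)$, the pullback of $\mu$ to $B'\times_BZ$ is the sum of the indicator functions of $d$ sections. Thus $\mu$ is constructible.

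It also satisfies (2). Choose classical neighbourhoods on which $\pi$ is finite and $z$ is the only point over $\pi(z)$. There $\pi_*\mu$ is the constant $\mu(z)$, and (2) over $z$ follows from $\pi_*\psi=\psi\pi_*$. By Zariski's main theorem, the local degree of a dominant quasi-finite $Z\to B$ is likewise constructible and satisfies (2).

**Families.** For a variety $W$, define a presheaf on varieties by
$$F(W)(T)=\mathbb F(T\times W\to T).$$
Let $F_r(W)$ consist of those $\beta$ with $\dim\operatorname{supp}\beta_t\le r$ for all $t$. In particular $F_{-1}=0$.

A *cover* of $T$ is a finite family obtained by composing open covers and proper surjections. "Locally on $T$" means after pullback to a cover. Locally, $T$ is smooth and connected.

**Lemma 2.2.** *Let $T$ be smooth and connected and let $\beta\in F(W)(T)$. Every component of $\operatorname{supp}\beta$ dominates $T$. If $\dim\operatorname{supp}\beta_t\le r$ for general $t$, then $\beta\in F_r(W)(T)$.*

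*Proof.* Suppose a component does not dominate $T$, and let $z$ be a general point of it. Choose a disc through the image of $z$ that meets the image of the component only at its centre. Then (1) gives $\beta(z)=0$, a contradiction. For the second assertion, apply the first to a general smooth curve through a given point $t$. ∎

Call a function *elementary* if it is a base change of some $q_*\mu$, where $\mu$ is the degree function of a finite surjection $Z\to T\times\mathbb P^j$ and $q$ is a proper $T$-morphism. Elementary functions satisfy (2) over their base, since $T\times\mathbb P^j\to T$ is smooth.

**Lemma 2.3.** *Let $W$ be open in a complete variety $\overline W$, and let $\beta\in F_r(W)(T)$. Locally on $T$, $\beta$ is the restriction of an integer combination $\overline\beta$ of elementary functions on $T\times\overline W$. The support of $\overline\beta$ has fibres of dimension at most $r$ and lies in the inverse image of the closure of $\operatorname{supp}\beta$. If $r=0$, we may take $\overline\beta$ to be a combination of graphs of maps to $\overline W$.*

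*Proof.* We use induction on $r$, and may assume $T$ smooth and connected. Let $Z_i\subset T\times\overline W$ be the closures of the components of $\operatorname{supp}\beta$ of dimension $\dim T+r$. Let $m_i$ be the generic value of $\beta$ on $Z_i$.

Chow's lemma gives birational maps $q_i:Z_i'\to Z_i$ with $Z_i'$ closed in $T\times\mathbb P^N$. After a proper birational base change with smooth source, and passage to strict transforms, all fibres of $Z_i'\to T$ have dimension $r$. On an open cover of $T$, linear projections then give finite surjections $Z_i'\to T\times\mathbb P^r$. Let $\mu_i$ be their degree functions.

The function $q_{i*}\mu_i$ is generically $1$ on its support. By Lemma 2.2, $\beta-\sum m_iq_{i*}\mu_i|_{T\times W}$ lies in $F_{r-1}(W)(T)$, and induction applies. For $r=0$, pass further to the Galois covers described above. ∎

**Proposition 2.4.** *Conditions (1) and (2) are equivalent. Hence $\mathbb F$ is a bivariant theory.*

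*Proof.* Clearly (2) implies (1). Conversely, regard $\alpha$ as a function on $Y\times X$ supported on the graph of $f$. By Lemma 2.3 it satisfies (2) locally on $Y$. It remains to descend (2) along a proper surjection $p:\widetilde Y\to Y$.

Using multisections and Noetherian induction, choose a constructible $\nu$ on $\widetilde Y$ such that $p_*\nu$ is a nonzero constant $m$. Omitting pullbacks from the notation,
$$m\,\psi(\alpha\beta)=p_*\psi(\alpha\nu\beta)=p_*\big(\alpha\,\psi(\nu\beta)\big)=m\,\alpha\,\psi\beta.\qquad∎$$

## 3. Families parametrized by polyhedra

We use the semi-topological singular complex of Friedlander and Walker [FW]. For an abelian presheaf $P$ on varieties and a compact polyhedron $K$, put
$$P[K]=\varinjlim_{K\to T}P(T).$$
This is a filtered colimit over continuous maps from $K$ to varieties. Let $CP$ be the chain complex of the simplicial group $P[\Delta^\bullet]$.

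The functor $C$ is exact and commutes with colimits. If $\mathbb Z[T]$ is the free presheaf represented by $T$, then $C\mathbb Z[T]$ is the singular chain complex $C_*(T)$. Call $P\to P'$ an *equivalence* if $CP\to CP'$ is a quasi-isomorphism.

A morphism $P\to P'(B\times-)$ and a path in the variety $B$ give a chain homotopy between the maps at the two ends of the path, by the usual prism construction.

Call $P\to P'$ a *local isomorphism* if every section of its kernel and cokernel vanishes on a cover. The next lemma is a case of the recognition principle of [FW].

**Lemma 3.1.** *Local isomorphisms are equivalences.*

*Proof.* Let $\mathcal R$ be the sieve generated by a cover of $T$. Resolving $\mathbb Z[\mathcal R]$ by the Čech complex shows that $C\mathbb Z[\mathcal R]$ computes the homology of the Čech nerve. Open covers, proper surjections and their composites satisfy universal cohomological descent [D, 5.3.5]. Taking coefficients $\mathbb Q/\mathbb Z$, we conclude that $C(\mathbb Z[T]/\mathbb Z[\mathcal R])$ is acyclic.

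A locally zero presheaf $P$ is a quotient of a sum of such presheaves $\mathbb Z[T]/\mathbb Z[\mathcal R]$. The kernel $P_1$ is again locally zero, and $H_k(CP)=H_{k-1}(CP_1)$. Induction on $k$ shows that $CP$ is acyclic. ∎

The following is a variant of Jouanolou's trick [J].

**Lemma 3.2.** *For every variety $X$ there are an affine variety $N$, an open set $X'\subset X\times N$, and a smooth morphism $\widetilde X\to X'$ such that $\widetilde X$ is affine and $\widetilde X\to X$ has a continuous section. The morphism $\widetilde X\to X'$ is a base change of a smooth morphism of smooth quasi-affine varieties.*

*Proof.* Take a finite affine open cover $(U_j)$ of $X$, and put
$$N=\Big\{(\rho_j,\rho_j')_j:\ \rho_j\rho_j'=0,\ \sum\rho_j=1\Big\},\qquad X'=(X\times N)\setminus\bigcup_j\,(X\setminus U_j)\times\{\rho_j'=0\}.$$
Over $\{\rho_j\neq0\}\subset N$, the variety $X'$ is open in $U_j\times N$. So $X'\to N$ is quasi-affine, and hence so is $X'$. A continuous section $X\to X'$ is given by a partition of unity $(\rho_j)$ subordinate to the cover, together with functions $\rho_j'$ vanishing exactly on the supports of the $\rho_j$.

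Embed $X'$ as a closed subset of some $\Omega=\mathbb A^m\setminus\{g_1=\dots=g_k=0\}$. Let $\widetilde X$ be the restriction to $X'$ of $\{(x,b):\sum b_ig_i(x)=1\}\to\Omega$. It is affine, and $b_i=\overline{g_i}/\sum_j|g_j|^2$ is a continuous section. ∎

Two elements of $P[K]$ are *homotopic* if they are the ends of an element of $P[K\times[0,1]]$.

**Lemma 3.3.** *For $P=F_r(W)$ there is a natural isomorphism*
$$P[K]/\text{homotopy}\ \cong\ \operatorname{Hom}_{D(\mathbb Z)}(C_*(K),CP).$$

*Proof.* If $T=T_1\cup T_2$ is a closed cover, every holomorphic disc in $T$ lies in $T_1$ or in $T_2$. Therefore
$$P(T)=P(T_1)\times_{P(T_1\cap T_2)}P(T_2).\tag{3}$$
Let $\mathcal O(K)$ be the algebra of continuous complex functions on $K$. By Lemma 3.2, $P[K]=\varinjlim P(\operatorname{Spec}\Lambda)$, over the finitely generated subalgebras $\Lambda\subset\mathcal O(K)$. By finite presentation, we may use any filtered system of reduced finitely generated algebras with colimit $\mathcal O(K)$.

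Let $K=K_1\cup K_2$ be a union of subpolyhedra, with vanishing ideals $J_1,J_2$. By Tietze's theorem,
$$\mathcal O(K)/J_i=\mathcal O(K_i),\qquad\mathcal O(K)/(J_1+J_2)=\mathcal O(K_1\cap K_2).$$
Apply (3) to the closed cover of $\operatorname{Spec}\Lambda$ defined by the ideals $\Lambda\cap J_i$, and pass to the colimit. This gives $P[K]=P[K_1]\times_{P[K_1\cap K_2]}P[K_2]$.

Consequently, for an ordered triangulation $K_\bullet$ of $K$, we have $P[K]=\operatorname{Hom}(K_\bullet,P[\Delta^\bullet])$. The same holds for $K\times[0,1]$. The Dold–Kan correspondence now gives the isomorphism. It is natural because it is induced by pullback along all singular simplices of $K$. ∎

## 4. The structure theorem

Fix a variety $X$ and a complete subvariety $E\subset X$, possibly empty. For a locally closed $W\subset X$ and $\beta\in F(\mathbb A^n\times W)(T)$, let $S(\beta)\subset T\times X$ be the closure of the projection of $\operatorname{supp}\beta$. A superscript $E$ denotes the subpresheaf defined by
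$$S(\beta)\cap(T\times E)=\emptyset.$$

**Proposition 4.1.** *For $r\le n$, the map*
$$\bigoplus_{j=0}^rF_0^E(\mathbb A^{n-j}\times W)\longrightarrow F_r^E(\mathbb A^n\times W),\qquad(\mu_j)\longmapsto\sum_j1_{\mathbb A^j}\times\mu_j,$$
*is an equivalence.*

The moving argument below adapts ideas of Lawson [L] and Suslin [Su] from cycles to constructible functions.

*Proof.* If $W^\circ\subset W$ is open, the sequence
$$0\to F_s^E(\mathbb A^m\times(W\setminus W^\circ))\to F_s^E(\mathbb A^m\times W)\to F_s^E(\mathbb A^m\times W^\circ)$$
is exact, and its last map is locally surjective by Lemma 2.3. By Lemma 3.1 and Noetherian induction, we may assume that $W$ is affine.

Put $V=\mathbb A^{n-r}\times W$. By induction on $r$, it suffices to prove that
$$F_0^E(V)\oplus F_{r-1}^E(\mathbb A^r\times V)\to F_r^E(\mathbb A^r\times V)\tag{4}$$
is an equivalence. All constructions below preserve the condition defined by $E$, and we omit the superscript.

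For $s=r-1,r$, write $F_s=F_s(\mathbb A^r\times V)$ and define subpresheaves $F_s^{\rm qf}\subset F_s^{\rm eq}\subset F_s$ as follows.

- In $F_s^{\rm eq}$, the fibres of $\operatorname{supp}\beta\to T$ have dimension at most $r$.
- In $F_s^{\rm qf}$, the map $\operatorname{supp}\beta\to T\times\mathbb A^r$ is quasi-finite.

The inclusion $F_s^{\rm eq}\subset F_s$ is a local isomorphism by Lemma 2.3.

*Step 1: $F_s^{\rm qf}\to F_s^{\rm eq}$ is an equivalence.* Embed $V$ in $\mathbb A^N$. Let $\mathcal P_d$ be the space of polynomial maps $\mathbb A^N\to\mathbb A^r$ of degree at most $d$. Let $Z\subset T\times\mathbb A^r\times V$ be closed, with fibres over $T$ of dimension at most $r$. We claim that for $d>\dim T+r+1$ and general $h\in\mathcal P_d$, all the sets
$$\{v\in V:(t,c+\lambda h(v),v)\in Z\},\qquad t\in T,\ c\in\mathbb A^r,\ \lambda\ne0,\tag{5}$$
are finite.

Consider the variety of tuples $(t,c,\lambda,(z_i,v_i)_{i=1}^d,h)$ with $\lambda\neq0$, $(z_i,v_i)\in Z_t$, the $v_i$ distinct, and $z_i=c+\lambda h(v_i)$. By interpolation, these equations impose $dr$ independent conditions on $h$. The variety therefore has dimension at most $\dim T+r+1+\dim\mathcal P_d$, and its fibre over a general $h$ has dimension less than $d$. An infinite set (5) would give a fibre of dimension at least $d$. This proves the claim.

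Each $h$ defines a homotopy of $F_s^{\rm eq}$, parametrized by $\lambda\in\mathbb A^1$:
$$\beta(t,z,v)\longmapsto\beta(t,z+\lambda h(v),v).$$
Let $a\in CF_s^{\rm eq}$ satisfy $\partial a\in CF_s^{\rm qf}$. Represent $a$ by a section of $F_s^{\rm eq}$ and $\partial a$ by a section of $F_s^{\rm qf}$. Choose $h$ general for both supports. At $\lambda=1$ the chain $a$ has moved into $CF_s^{\rm qf}$, and the whole homotopy of $\partial a$ lies in $CF_s^{\rm qf}$. Hence $a$ is a boundary in $CF_s^{\rm eq}/CF_s^{\rm qf}$.

*Step 2: splitting off the top dimension.* Let $Q(T)$ consist of the functions in $\mathbb F(T\times\mathbb A^r\times V\to T\times\mathbb A^r)$ whose support is quasi-finite over $T\times\mathbb A^r$. By Proposition 2.4, $Q\subset F_r^{\rm qf}$. We claim that
$$Q\oplus F_{r-1}^{\rm qf}\to F_r^{\rm qf}$$
is a local isomorphism.

If $\mu$ lies in both summands, no component of $\operatorname{supp}\mu_t$ dominates $\mathbb A^r$. So $\mu_t=0$ for all $t$, by Lemma 2.2.

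Now let $T$ be smooth and connected and $\beta\in F_r^{\rm qf}(T)$. The components of $\operatorname{supp}\beta$ of dimension $\dim T+r$ are quasi-finite and dominant over $T\times\mathbb A^r$. Their degree functions $\mu_i$ lie in $Q(T)$. If $m_i$ are the generic values of $\beta$ on them, then $\beta-\sum m_i\mu_i\in F_{r-1}^{\rm qf}(T)$ by Lemma 2.2. This proves the claim.

*Step 3: contraction.* Let $Q_0\subset F_0(V)$ consist of the functions whose support is quasi-finite over $T$. This inclusion is a local isomorphism by Lemma 2.3. The map $Q_0\to Q$, $\mu\mapsto1_{\mathbb A^r}\times\mu$, has a left inverse given by restriction to $z=0$. The base change $\mu(t,z,v)\mapsto\mu(t,\lambda z,v)$ shows that this is a homotopy inverse.

Together these steps prove that (4) is an equivalence. ∎

Taking graphs gives a map $\mathbb Z[X]\to F_0(X)$, and so a map $C_*(X)\to CF_0(X)$. Fix a singular fundamental cycle of $\mathbb P^1$. Let $e\in C_2F_0(\mathbb A^1)$ be its image under $\mathbb Z[\mathbb P^1]\to F_0(\mathbb P^1)\to F_0(\mathbb A^1)$. Exterior products of functions and the shuffle map define products of chains, written $\times$.

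**Lemma 4.2.** *Multiplication by $e^{\times k}$ is a quasi-isomorphism*
$$C_*(X,X\setminus E)[2k]\to C\big(F_0(\mathbb A^k\times X)/F_0^E(\mathbb A^k\times X)\big).$$

*Proof* (compare [SV]). Put $L=\mathbb Z[\mathbb P^1]/\mathbb Z[\infty]$. By Lemma 3.1 and the Eilenberg–Zilber theorem, it suffices to show that
$$L^{\otimes k}\otimes\big(\mathbb Z[X]/\mathbb Z[X\setminus E]\big)\to F_0/F_0^E$$
is a local isomorphism.

Let $T$ be irreducible. The source has a basis consisting of the maps $T\to(\mathbb P^1)^k\times X$ that have no coordinate identically $\infty$ and whose image in $X$ meets $E$. Their graphs are generically disjoint. So a nonzero combination $\beta$ of them has $S(\beta)\cap(T\times E)\ne\emptyset$. This proves local injectivity.

Choose a compactification $\overline X$. By Lemma 2.3, every section of $F_0$ is locally a combination of restricted graphs of maps $(z,x):T\to(\mathbb P^1)^k\times\overline X$. Such a graph is in the image over $x^{-1}(X)$, and lies in $F_0^E$ over $x^{-1}(\overline X\setminus E)$. These two sets form an open cover because $E$ is complete. This proves local surjectivity. ∎

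Define the stable complex of constructible functions by
$$A(X)=\varinjlim_n\ CF(\mathbb A^n\times X)[-2n].$$
The transition maps are $a\mapsto a\times e$, with the new affine coordinate placed last. Define $A^E(X)\subset A(X)$ similarly.

Let $u(a)=1_{\mathbb A^1}\times a$, with the new coordinate placed first. This commutes with the transition maps and defines an endomorphism of $A(X)$ of homological degree $-2$. Taking graphs therefore gives a $\mathbb Z[u]$-linear chain map $\iota:C_*(X)[u]\to A(X)$.

**Theorem 4.3.** *For every complete subvariety $E\subset X$, the map*
$$\iota:C_*(X,X\setminus E)[u]\to A(X)/A^E(X)$$
*is a quasi-isomorphism.*

*Proof.* Apply Proposition 4.1 with $W=X$, once for $E$ and once for the empty set, and take the quotient. Apply Lemma 4.2 to each summand. Then pass to the colimit, first over $n$ and then over $r$. ∎

## 5. Existence

### Bivariant homology in dual form

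Let $\omega_X$ be the dualizing complex. Verdier duality gives
$$\mathbb H^i(X\xrightarrow fY)=\operatorname{Hom}(f^*\omega_Y,\omega_X[i]).$$
Omitting shifts, the operations of [FM, §7.3] on even classes become the following.

- The product is $a\bullet b=a\circ f^*b$.
- For $X\xrightarrow pY\xrightarrow gZ$ with $p$ proper, $p_*a$ is the adjoint $g^*\omega_Z\to Rp_*\omega_X$ of $a$, followed by the trace $\operatorname{tr}_p:Rp_*\omega_X\to\omega_Y$.
- For proper $g:Y'\to Y$, identify $f^*Rg_*=Rg'_*f'^*$. Then $g^*a$ is the unique class $a'$ such that
$$\operatorname{tr}_{g'}\circ Rg'_*(a')=a\circ f^*(\operatorname{tr}_g).\tag{6}$$

### Sheafification

A *complex with supports* on $X$ is a chain complex $G$ together with a classically closed set $|a|\subset X$ for each chain $a$, such that
$$|0|=\emptyset,\qquad|a-b|\subset|a|\cup|b|,\qquad|\partial a|\subset|a|.$$
Let $G^\sim$ be the complex of sheaves associated with $U\mapsto G/\{a:|a|\cap U=\emptyset\}$, for classically open $U$. Its stalk at $x$ is $G/\{a:x\notin|a|\}$.

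Given $f:X\to Y$, a chain map $m:G_Y\to G_X$ with $|ma|\subset f^{-1}|a|$ induces a map $f^*G_Y^\sim\to G_X^\sim$. For proper $p:X\to Y$, let $p_\#G$ denote $G$ with the supports $p(|a|)$. There is a natural map
$$(p_\#G)^\sim\to Rp_*G^\sim.\tag{7}$$

For singular chains with their usual supports, $C_*(X)^\sim$ is the standard model of $\omega_X$ (see [Br, Ch. V]). In this case (7) is a quasi-isomorphism, and pushforward of chains induces the trace.

Say that $a\in A(X)$ *avoids* a subset $U\subset X$ if, at some level $n$, it has a representative $(\sigma:\Delta^k\to T,\beta)$ with
$$S(\beta)\cap(\sigma(\Delta^k)\times U)=\emptyset.$$
This property persists under refinement of the representative, sums, faces and stabilization. A chain avoiding two sets therefore avoids their union. By compactness of $\Delta^k$, a chain avoiding a point avoids a classical neighbourhood of it. Let $|a|$ be the set of points not avoided by $a$. This makes $A(X)$ a complex with supports, and $\iota$ does not increase supports.

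Let $E$ be complete. If $|a|\cap E=\emptyset$, then $a$ avoids $E$ by compactness. Removing from $T$ the closed image of $S(\beta)\cap(T\times E)$ shows that $a\in A^E(X)$. The converse is clear. Applying Theorem 4.3 to points and to fibres of proper maps now gives two facts.

- **(i)** The map $\iota$ identifies $A(X)^\sim$ with $\omega_X[u]=\bigoplus_{j\ge0}\omega_X[-2j]$.
- **(ii)** For proper $p$, the map (7) identifies $(p_\#A(X))^\sim$ with $Rp_*\omega_X[u]$.

Euler integration $p_*:A(X)\to A(Y)$ commutes with $u$ and $\iota$, and satisfies $|p_*a|\subset p(|a|)$. Under (i) and (ii) it therefore induces $\operatorname{tr}_p[u]$.

### The transformation

For $\alpha\in\mathbb F(X\xrightarrow fY)$, Proposition 2.4 shows that $\beta\mapsto\alpha\cdot f^*\beta$ defines a $u$-linear chain map
$$m_\alpha:A(Y)\to A(X),\qquad|m_\alpha a|\subset f^{-1}|a|.$$
By (i), it induces the $u$-linear extension of a morphism
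$$\gamma(\alpha)\in\operatorname{Hom}(f^*\omega_Y,\omega_X[u])=\bigoplus_{j\ge0}\mathbb H^{-2j}(X\to Y).$$
Only finitely many $j$ contribute, because dualizing complexes are bounded. Clearly $\gamma$ is additive.

*Products.* We have $m_{\alpha\bullet\beta}=m_\alpha m_\beta$, so $\gamma(\alpha\bullet\beta)=\gamma(\alpha)\bullet\gamma(\beta)$.

*Pushforward.* Let $X\xrightarrow pY\xrightarrow gZ$ with $p$ proper. The map $g^*A(Z)^\sim\to(p_\#A(X))^\sim$ induced by $m_\alpha$ corresponds under (ii) to the adjoint of $\gamma(\alpha)$. The projection formula for functions says that $m_{p_*\alpha}=p_*m_\alpha$. Hence $\gamma(p_*\alpha)=p_*\gamma(\alpha)$.

*Base change.* First let $g:Y'\to Y$ be proper. On functions we have $g'_*m_{g^*\alpha}=m_\alpha g_*$. Sheafify both sides as maps $f^*(g_\#A(Y'))^\sim\to A(X)^\sim$. By (ii) and the naturality of (7), the resulting identity is (6) for $a=\gamma(\alpha)$ and $a'=\gamma(g^*\alpha)$. Thus $\gamma(g^*\alpha)=g^*\gamma(\alpha)$.

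Next let $j:Y'\to Y$ be an open embedding. On $C_*(Y')$ we have $m_{1_j}\iota_Y=\iota_{Y'}$, so $\gamma(1_j)=[j]$. Apply $\gamma$ to the identity $j^*\alpha\bullet1_j=1_{j'}\bullet\alpha$. Since multiplication on the right by $[j]$ is injective, we get $\gamma(j^*\alpha)=j^*\gamma(\alpha)$.

Every morphism is an open embedding followed by a proper map. So $\gamma$ commutes with all base changes.

### Normalization

First take $X=\mathbb A^1$. In $CF(\mathbb A^1\times X)$, the stabilization of $1_X$ and the chain $u(e)$ differ by exchanging the two coordinates. They are homologous because $GL_2(\mathbb C)$ is connected. In each stalk, $e\in CF(X)$ is homologous to $\iota$ of the local orientation class, by subdivision. Hence $\gamma(1_{\mathbb A^1})=[\mathbb A^1]$.

For a smooth morphism $h:X\to Y$, write $\gamma(1_h)=\phi(h)\bullet[h]$ with $\phi(h)\in H^*(X)$. Applied to projections of vector bundles, this defines a characteristic class $\phi(V)$. It is multiplicative on direct sums and equals $1$ on trivial bundles. It is also multiplicative on exact sequences, since an extension deforms to the split extension over $\mathbb A^1$.

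By Lemma 3.2, every line bundle is pulled back from a projective space after a base change that is injective on cohomology. So $\phi(L)=\Phi(c_1(L))$ for a single series $\Phi=1+a_1x+a_2x^2+\cdots\in\mathbb Z[[x]]$.

The deformation to the normal bundle of the diagonal of $X\times_YX$ is smooth over $X\times\mathbb A^1$ and has a section. Its restrictions over $1$ and $0$ are $X\times_YX\to X$ and $T_h\to X$. Pulling $\phi$ back along the section gives $\phi(h)=\phi(T_h)$.

Finally, pushforward along $\mathbb P^n\to pt$ shows that the coefficient of $x^n$ in $\Phi^{n+1}$ is $\chi(\mathbb P^n)=n+1$. This coefficient is $(n+1)a_n$ plus a polynomial in $a_1,\dots,a_{n-1}$. These equations therefore determine $\Phi$, and $\Phi=1+x$ solves them. By the splitting principle,
$$\gamma(1_h)=c(T_h)\bullet[h].$$
This proves existence in Theorem A.

## 6. Uniqueness

The following lemma removes support conditions. It uses a relative form of the quadrics studied in [ADF].

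**Lemma 6.1.** *Let $X\subset B$ be the zero set of a section $s$ of a vector bundle $V$. Put*
$$B'=\{(\lambda,a)\in\mathbb A^1\times V^\vee:\ \lambda(1-\lambda)=a(s)\},$$
*with projection $q:B'\to B$. Then $q$ is smooth, and $q^{-1}X=X_0\sqcup X_1$, where $\lambda=i$ on $X_i$. With any coefficients, the composite*
$$H^*_X(B)\xrightarrow{q^*}H^*_{X_1}(B')\to H^*(B')\tag{8}$$
*is injective.*

*Proof.* The derivatives $1-2\lambda$ and $s$ do not vanish together on $B'$, so $q$ is smooth. Each map $B'\setminus X_i\to B$ is smooth, and its fibres are affine spaces. For such a map $\pi$, the counit $R\pi_!\pi^!\to\mathrm{id}$ is an isomorphism on stalks. So $\pi^*$ is fully faithful and induces isomorphisms on cohomology, with or without supports.

For $i=0$, this and excision show that the first map in (8) is an isomorphism. For $i=1$, it shows that $H^*(B')\to H^*(B'\setminus X_1)$ is surjective. The second map in (8) is therefore injective. ∎

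Now let $\gamma$ be *any* bivariant Chern class with coefficients in $R=\mathbb Z$ or $\mathbb Q$. We make no assumption about the degrees of its components. If $\gamma$ is defined only on quasi-projective varieties, all constructions below stay in that category.

The identification $\mathbb H^{*-2n}(T\times\mathbb A^n\to T)=H^*(T)$ gives natural additive maps
$$\gamma_n:F(\mathbb A^n)(T)\to H^*(T;R).$$
They satisfy
$$\gamma_{n+m}(\beta\times\beta')=\gamma_n(\beta)\gamma_m(\beta'),\qquad\gamma_n(1_{\mathbb A^n})=1.\tag{9}$$

### Step 1: reduction to affine varieties

Pullback from a point shows that $\gamma$ preserves units. For an open embedding $j:U\to X$, the pullback $\mathbb H(U\to X)\to\mathbb H(U\to U)$ is an isomorphism, so $\gamma(1_j)=[j]$. Thus $\gamma$ commutes with restriction to open subsets of the source.

For a smooth morphism $h$ of smooth varieties, multiplicativity, normalization and Poincaré duality give $\gamma(1_h)=c(T_h)\bullet[h]$. The same formula then holds for base changes of $h$.

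Given $\alpha\in\mathbb F(X\to Y)$, apply Lemma 3.2 to $X$. Base change $\alpha$ to $Y\times N$, restrict to $X'$, and multiply on the left by $1_{\widetilde X\to X'}$. The corresponding operation on $\mathbb H$ does not depend on $\gamma$. Up to a shift and an invertible Chern class, it is the pullback
$$H^*(X,f^!R)\to H^*(\widetilde X,\pi^*f^!R),\qquad\pi:\widetilde X\to X,$$
because $(f\times\mathrm{id}_N)^!R=f^!R\boxtimes R_N$. This map is injective, since $\pi$ has a continuous section. So we may assume that $X$ is affine.

Now apply Lemma 3.2 to the target. Base change along $\widetilde Y\to Y$ is injective on $\mathbb H$, because $\mathbb H$ has pullbacks along continuous maps and $\widetilde Y\to Y$ has a section. The variety $X\times_Y\widetilde Y$ is affine. So we may assume that $Y$ is affine too.

### Step 2: the maps $\gamma_n$ determine $\gamma$

Embed $X$ as a closed subset of $B=Y\times\mathbb A^n$, with equations $s_1,\dots,s_k$. Form $B'$ as in Lemma 6.1, and define
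$$\Theta:B'\times\mathbb A^n\to B,\qquad\big((y,v,\lambda,a),z\big)\mapsto(y,v+\lambda^2z).$$
On $\Theta^{-1}X$, each $s_i(y,v)$ is divisible by $\lambda^2$. The equation of $B'$ therefore gives $\lambda(1-\lambda G)=0$ there, for some regular function $G$. Hence $\Sigma=\Theta^{-1}X\cap\{\lambda\ne0\}$ is closed in $B'\times\mathbb A^n$.

Over $B'$, the set $\Sigma$ is isomorphic to the open subset $\{\lambda\ne0\}$ of $X\times_YB'$. Thus
$$\widetilde\alpha=1_\Sigma\cdot\Theta^*\alpha\in F(\mathbb A^n)(B')$$
is obtained from $\alpha$ by base change, open restriction and pushforward along a closed embedding.

Where $\lambda\ne0$, the map $\Theta$ is a complex affine isomorphism on the fibres $\mathbb A^n$. It follows that $\gamma(\widetilde\alpha)$ is the image of $\gamma(\alpha)\in H^*_X(B)$ under
$$H_X^*(B)\xrightarrow{\Theta^*}H^*_\Sigma(B'\times\mathbb A^n)\to H^*(B'\times\mathbb A^n).$$
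Restrict to $z=0$, where $\Sigma$ becomes $X_1$. We find that $\gamma_n(\widetilde\alpha)$ is the image of $\gamma(\alpha)$ under the injection (8). So the maps $\gamma_n$ determine $\gamma$.

### Step 3: reduction to cohomology operations

By naturality, $\gamma_n$ extends to maps $F(\mathbb A^n)[K]\to H^*(K;R)$. These are natural in the compact polyhedron $K$, and hence homotopy invariant.

Lemma 4.2, with $X=E=pt$, gives $CF_0(\mathbb A^n)\simeq\mathbb Z[2n]$ with generator $e^{\times n}$. By Lemma 3.3,
$$F_0(\mathbb A^n)[K]/\text{homotopy}=H^{2n}(K;\mathbb Z).\tag{10}$$
Exterior products correspond to cup products, since $e^{\times n}\times e^{\times m}=e^{\times(n+m)}$. Restricting $\gamma_n$ to $F_0$ therefore gives additive cohomology operations
$$\theta_n:H^{2n}(K;\mathbb Z)\to H^*(K;R),\qquad\theta_{n+m}(xy)=\theta_n(x)\theta_m(y).$$

Given $\beta\in F(\mathbb A^n)(T)$, choose a homotopy equivalence $K\to T$ from a compact polyhedron. By Proposition 4.1 and Lemma 3.3, the image of $\beta$ in $F(\mathbb A^n)[K]$ is homotopic to a sum $\sum_j1_{\mathbb A^j}\times\mu_j$ with $\mu_j\in F_0(\mathbb A^{n-j})[K]$. By (9),
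$$\gamma_n(\beta)|_K=\sum_j\theta_{n-j}(\mu_j).$$
The $\mu_j$ do not depend on $\gamma$. It remains to show that every $\theta_n$ is the canonical map $H^{2n}(K;\mathbb Z)\to H^{2n}(K;R)$.

### Step 4: the operations are trivial

The operation $\theta_1(x)$ is a power series in $x$. Additivity on products of projective spaces forces $\theta_1(x)=cx$, since $R$ is torsion-free.

Consider the diagonal of $\mathbb P^1\times\mathbb P^1$, restricted to $\mathbb P^1\times\mathbb A^1$. Its indicator function represents the positive generator of $H^2(\mathbb P^1)$ in (10). This function is a closed pushforward of $1_j$, for $j:\mathbb A^1\to\mathbb P^1$. So $\gamma_1$ sends it to the class of the restricted diagonal, which is the same generator. Hence $c=1$.

Multiplicativity now shows that the $\theta_n$ commute with double suspension. Eilenberg–MacLane spaces have finite type, so the components of the $\theta_n$ that raise degree by $i$ define a stable operation $\theta^{(i)}\in H^i(H\mathbb Z;R)$. It is zero for $i<0$ and canonical for $i=0$. For $R=\mathbb Q$ these groups vanish when $i>0$, and we are done.

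For $R=\mathbb Z$ we use two classical results.

- **Cartan [C].** For $i>0$, the group $H^i(H\mathbb Z;\mathbb Z)$ is finite, and its $p$-primary part is killed by $p$.
- **Milnor [Mi].** The dual Steenrod algebra is $\mathbb F_2[\xi_1,\xi_2,\dots]$ for $p=2$. For odd $p$ it is the tensor product of $\mathbb F_p[\xi_1,\xi_2,\dots]$ with an exterior algebra on generators of odd degree. It contains $\mathcal B=H_*(H\mathbb Z;\mathbb F_p)$ as a subalgebra. Put $\eta_i=\xi_i^2$ for $p=2$ and $\eta_i=\xi_i$ for odd $p$. Each $\eta_i$ comes from the homology of $K(\mathbb Z,2)$.

Pairing with the $\theta^{(i)}$ defines a linear form $\ell:\mathcal B\to\mathbb F_p$. The product of $\mathcal B$ is induced by the cup product maps of Eilenberg–MacLane spaces. So multiplicativity of $\theta$ gives $\ell(bb')=\pm\ell(b)\ell(b')$ for homogeneous $b,b'$. Since $\theta_1$ is the identity, $\ell(\eta_i)=0$ for all $i\ge1$.

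If $b\in\mathcal B$ is homogeneous of positive degree, then $b^p$ is a polynomial in the $\eta_i$ without constant term. Therefore $\ell(b)^p=\pm\ell(b^p)=0$. Thus for $i>0$ the operation $\theta^{(i)}$ vanishes modulo every prime. By Cartan's theorem it is zero. This completes the proof of Theorem A. ∎

**Remark 6.2.** Let $\mathbb F'\subset\mathbb F$ be a bivariant subtheory containing the degree functions and all $1_h$ with $h$ smooth. Suppose that membership in $\mathbb F'$ can be tested on finite closed covers of the target. By Lemma 2.3, the presheaves $F'_r(W)$ are locally isomorphic to $F_r(W)$, and they satisfy (3). The proof above then shows that $\gamma|_{\mathbb F'}$ is the only bivariant Chern class on $\mathbb F'$.

**Remark 6.3.** Uniqueness fails with coefficients in $\mathbb F_2[\varepsilon]/(\varepsilon^2)$. Milnor's operation $Q_1$ is a stable derivation, so $1+\varepsilon Q_1$ induces a Grothendieck transformation on bivariant homology [FM, §4]. It fixes Chern classes and complex Thom classes. Hence $\gamma+\varepsilon Q_1\gamma$ is a bivariant Chern class. It differs from $\gamma$ by (10), since $Q_1$ is nonzero on the fundamental class of $K(\mathbb Z,4)$.

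## 7. Proof of Theorem B

Recall that $\mathbb K_{\rm alg}(X\xrightarrow fY)$ is the Grothendieck group of $f$-perfect complexes, with pullbacks for Tor-independent squares. Let $\tau'$ be a Grothendieck transformation with the stated normalization. We show that $\tau'=\tau$ on successively larger classes of morphisms.

*Maps to a point.* By resolution, $\mathbb K_{\rm alg}(X\to pt)$ is generated by proper pushforwards of structure sheaves of smooth varieties. So $\tau'=\tau$ on this group.

*Identity maps.* For smooth $M$, multiplication by $\operatorname{td}(TM)\cap[M]$ is injective on cohomology. So $\tau'=\tau$ on $K^0(M)$, as in [Y]. Every vector bundle on a quasi-projective scheme is pulled back from a product of a Grassmannian and a projective space, component by component. Hence $\tau'=\tau=\operatorname{ch}$ on every $K^0(B)$.

*Closed embeddings.* A closed subscheme $X$ of a quasi-projective scheme $B$ is the zero scheme of a section of a vector bundle. Form $q:B'\to B$ as in Lemma 6.1, whose proof does not use reducedness. Base change along $q$ is allowed because $q$ is flat. Let $i:q^{-1}X\to B'$ be the inclusion, and regard $[\mathcal O_{X_1}]$ as an element of $K^0(q^{-1}X)$. For $\xi\in\mathbb K_{\rm alg}(X\to B)$, the image of $\tau'(\xi)$ under the injection (8) is
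$$\operatorname{ch}\big(i_*([\mathcal O_{X_1}]\bullet q^*\xi)\big).$$
The same holds for $\tau(\xi)$, so $\tau'(\xi)=\tau(\xi)$.

*All morphisms.* Factor $f$ as a closed embedding $X\to Y\times U$ followed by the projection $\pi:Y\times U\to Y$, with $U$ open in a projective space. A complex is $f$-perfect exactly when it is perfect relative to this embedding. So every class has the form $\xi\bullet[\mathcal O_\pi]$ with $\xi\in\mathbb K_{\rm alg}(X\to Y\times U)$. The class $[\mathcal O_\pi]$ is pulled back from $U\to pt$. The two transformations agree on both factors, and hence on the product. ∎
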